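\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{rem}[theo]{Remark}
\def\RR{\mathbb R}
\def\PP{\mathbb P}
\def\QQ{\mathbb Q}
\def\EE{\mathbb E}
\def\cM{\mathcal M}
\def\cE{\mathcal E}
\def\cF{\mathcal F}
\def\LB{\mathcal{LB}}
\def\sM{\mathsf M}
\def\la{\langle}
\def\ra{\rangle}
\def\eps{\varepsilon}

\title{\textbf{Renormalized local competition for Lotka--Volterra superprocesses in the plane}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider several species which diffuse in a heterogeneous planar habitat, are subject to demographic noise, and compete for resources through kernels of range $\eps$. The populations are singular measures, so the competition terms have no direct meaning when $\eps=0$. We prove that, once an explicit multiple of $\log(1/\eps)$ is added to each growth rate, the process converges as $\eps\to0$ to a Markov process which does not depend on the kernels. The convergence holds at a polynomial rate, both on path space and, for the finite-dimensional distributions, in total variation. The limit solves the stochastic Lotka--Volterra system with renormalized local competition, and it is not a super-Brownian motion. No smallness or symmetry of the competition rates is assumed. For one species, this constructs the stochastic Fisher--KPP equation with branching noise in two space dimensions. The proof compares two nearby ranges by means of the semigroup without competition and of the dual Lipschitz distance between finite measures.
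\end{abstract}

\section{Introduction}

Competition for resources acts between neighbours. In the spatial models of Bolker and Pacala \cite{BP}, this is expressed by a death rate which increases with a weighted count of the surrounding individuals. If the population is large and its turnover is fast, demographic fluctuations survive in the limit and one obtains an interacting superprocess \cite{FM,E,EKLRT}. For $M$ species, it is formally described by
\begin{equation}\label{nonlocal}
\partial_tX^i=D_i\Delta X^i+\Big(r_i+a_i-\sum_{j=1}^Mc_{ij}\,C^{ij}_\eps*X^j\Big)X^i+\sqrt{\gamma_iX^i}\,\dot W^i .
\end{equation}
The $\dot W^i$ are independent space-time white noises, $r_i(x)+a_i$ is the growth rate of species $i$, and $C^{ij}_\eps$ is a probability density of range $\eps$.

\medskip\noindent
We study the limit $\eps\to0$, in which individuals only compete when they are at the same place. For $M=1$ the expected equation is
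\begin{equation}\label{local}
\partial_tX=D\Delta X+rX-cX^2+\sqrt{\gamma X}\,\dot W .
\end{equation}
This is the basic equation for a logistic population with demographic noise. In physics it is the Langevin equation of directed percolation, or Reggeon field theory \cite{CS,J}. On the line its solutions are functions, and it was studied and derived from the long range contact process by Mueller and Tribe \cite{MT94,MT95}. In the plane, the branching noise forces $X_t$ to be singular with respect to Lebesgue measure, and $X^2$ is infinite. Physicists' perturbation theory predicts that this divergence can be absorbed in the growth rate. To our knowledge, the construction of the corresponding process was open in every dimension larger than one.

\medskip\noindent
We solve this problem in the plane, for any number of species. We show that if
$$a_i=\frac{\gamma_ic_{ii}}{4\pi D_i}\,\log\frac1\eps+\text{an explicit constant},$$
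then the solution of \eqref{nonlocal} converges to a process which does not depend on the kernels. We also identify the equation that the limit solves. The term $a_i$ compensates for the competition that an individual suffers from its own close relatives.

\medskip\noindent
The closest earlier results are the following. Evans and Perkins \cite{EP94,EP98} and Mytnik \cite{My} studied two super-Brownian motions which kill each other through their collision local time, in dimensions up to three. These models have no competition within a species and need no renormalization. Durrett and Perkins \cite{DP} and Cox and Perkins \cite{CP} obtained scaling limits of planar contact and Lotka--Volterra particle systems. In their regimes only the interaction between close relatives survives, and the limit is a super-Brownian motion with linear drift. Renormalized self-intersection local times were constructed in \cite{Dy,AL,R}, as functionals of the free superprocess which do not act on its dynamics. In \cite{EKLRT} the range of interaction is sent to zero when the limit is deterministic. Recent work on local density dependence with branching noise, such as \cite{LXY}, concerns function-valued solutions.

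\medskip\noindent
Our starting point is the method used by Fontbona and M\'el\'eard \cite{FoM} to pass from nonlocal to local competition in a deterministic system. They show that the solutions form a Cauchy family for the dual Lipschitz distance. To do so they test the equations against the backward semigroup of the dispersive part, whose Lipschitz bounds do not involve the competition kernels. We apply this idea to the laws of the processes, with the semigroup of super-Brownian motion as the dispersive part.

Two further ingredients are needed. First, the drifts associated with the ranges $\eps$ and $\eps/2$ differ by a quantity which is not small, so Girsanov's formula does not show that the two laws are close. We therefore observe the processes only on a time grid of mesh much larger than $\eps^2$, and prove that such an observation retains almost no information on this difference. Second, the resulting gain is a power of $\eps$, whereas all our a priori bounds lose only powers of $\log(1/\eps)$. This last mechanism is familiar from Nelson's construction of the $\Phi^4_2$ model \cite{N}.

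\medskip\noindent
The following notation is used throughout.
\begin{itemize}
\item $\cM$ is the space of finite measures on $\RR^2$ with the weak topology. For $\nu\in\cM^M$ we write $\la\nu,1\ra=\sum_i\la\nu^i,1\ra$.
\item $\|f\|_{\LB}$ is the sum of the supremum norm and the Lipschitz constant of $f$. The dual norm is $\|\cdot\|_{\LB^*}$. For a vector of measures it is summed over the coordinates.
\item $d_T$ is the Prokhorov distance between laws on $C([0,T],\cM^M)$, this space being endowed with the uniform distance associated with $\|\cdot\|_{\LB^*}$. It is a complete metric. The total variation distance is $d_{TV}$.
\item $p_t(x)=(4\pi t)^{-1}e^{-|x|^2/4t}$, $P_t$ is convolution with $p_t$, and $P^i_t=P_{D_it}$.
\item The range $\eps$ is always small and $\ell=\log(1/\eps)$. We write $A\lesssim B$ if $A\le C\ell^kB$. The constants $C,k$ may depend on the data of the model, on the time horizon, on integrability exponents and on the constants in hypotheses of the same form. They never depend on $\eps$.
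\end{itemize}

\section{The model with nonlocal competition}

\subsection{Assumptions}

We work under the following hypotheses.

\medskip\noindent $(\mathbf H)$:
\begin{itemize}
\item[i)] $D_i>0$ and $\gamma_i>0$ are constants, and $r_i$ is a bounded continuous function on $\RR^2$.
\item[ii)] The $c_{ij}$ are nonnegative constants, with $c_{ii}>0$.
\item[iii)] The kernels $C^{ij}$ are Lipschitz, compactly supported probability densities on $\RR^2$, with $C^{ii}(0)>0$.
\end{itemize}
We set $C^{ij}_\eps(x)=\eps^{-2}C^{ij}(x/\eps)$ and define
\begin{equation}\label{counter}
a_i(\eps)=\frac{\gamma_ic_{ii}}{4\pi D_i}\int C^{ii}_\eps(x)\log\frac1{|x|}\,dx,
\end{equation}
$$b^i_\eps(\nu,x)=r_i(x)+a_i(\eps)-\sum_jc_{ij}\,C^{ij}_\eps*\nu^j(x).$$

Initial conditions are taken in the set $\cM_*$ of compactly supported $\mu\in\cM^M$ such that, for some $k$ and all $i$,
$$\sup_{\eps\le1/e}\ \ell^{-k}\|P_{\eps^2}\mu^i\|_\infty<\infty .$$
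This set contains all compactly supported measures with bounded densities. We will see that the dynamics preserves it.

\subsection{The $M$-type measure-valued dynamics}

Let $X$ be the canonical process on $C([0,\infty),\cM^M)$ and $(\cF_t)$ its right-continuous filtration. A law solves the martingale problem with drift $b=(b^i)$ and initial condition $\mu$ if $X_0=\mu$ and, for $f\in C^2_b(\RR^2)$, the processes
\begin{equation}\label{MP}
\sM^i_t(f)=\la X^i_t,f\ra-\la\mu^i,f\ra-\int_0^t\la X^i_s,D_i\Delta f+b^i(X_s,\cdot)f\ra\,ds
\end{equation}
are continuous local martingales with brackets
\begin{equation}\label{bracket}
\la\sM^i(f),\sM^j(g)\ra_t=\mathbf 1_{i=j}\,\gamma_i\int_0^t\la X^i_s,fg\ra\,ds .
\end{equation}
As usual, the $\sM^i$ extend to martingale measures and \eqref{MP} extends to smooth time-dependent test functions.

For $b=0$ the solution is the law $\QQ_\mu$ of $M$ independent super-Brownian motions, which we call the free process. We also write $\QQ_\mu$ for the expectation, and $\|\cdot\|_p$ for the norm of $L^p(\QQ_\mu)$.

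Suppose that $b$ is measurable, bounded above, and bounded on sets of bounded total mass. By Dawson's Girsanov theorem (see \cite{D}, \cite{EP94} and \cite[Section IV.1]{P}), the martingale problem then has a unique solution. This solution is Markov, and its density with respect to $\QQ_\mu$ on $\cF_t$ is
\begin{equation}\label{girs}
\cE_t=e^{N_t-\la N\ra_t/2},\qquad N_t=\sum_i\frac1{\gamma_i}\int_0^t\!\!\int b^i(X_s,x)\,\sM^i(ds,dx).
\end{equation}
For $b=b_\eps$ we denote it by $\PP^\eps_\mu$. This is the precise meaning of \eqref{nonlocal}.

\medskip
We will use four classical properties of the free process, which can be found in \cite[Chapters II and III]{P}.
\begin{itemize}
\item[(F1)] For bounded $f\ge0$, one has $\QQ_\mu[e^{-\la X^i_t,f\ra}]=e^{-\la\mu^i,V^i_tf\ra}$, where $V=V^i_tf$ solves $\partial_tV=D_i\Delta V-\frac{\gamma_i}2V^2$ with initial value $f$.
\item[(F2)] There is a kernel $R^i_t(x,d\omega)$ from $\RR^2$ to $\cM\setminus\{0\}$, of total mass $2/(\gamma_it)$, such that $V^i_tf(x)=\int(1-e^{-\la\omega,f\ra})R^i_t(x,d\omega)$. Hence $X^i_t$ is distributed as the sum of the points of a Poisson process with intensity $\int\mu^i(dx)R^i_t(x,\cdot)$.
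\item[(F3)] One has $\QQ_\mu[X^i_t]=P^i_t\mu^i$. Moreover, for bounded $g$,
\begin{align*}
\QQ_\mu\la X^i_t\otimes X^j_t,g\ra={}&\la P^i_t\mu^i\otimes P^j_t\mu^j,g\ra\\
&+\mathbf 1_{i=j}\,\gamma_i\int_0^t\!\!\int\EE\, g(z+B_u,z+B'_u)\,P^i_{t-u}\mu^i(dz)\,du,
\end{align*}
where $B,B'$ are independent Brownian motions with generator $D_i\Delta$, started at $0$.
\item[(F4)] If $\mu$ has compact support, then so has $X_t$, almost surely.
\end{itemize}

\section{Small range limit and the local Lotka--Volterra superprocess}

\subsection{Existence of the limit and renormalized equation}

The local competition term will be obtained as the limit of the functionals
\begin{equation}\label{Ldelta}
L^{i,\delta}_t(f)=\int_0^t\Big\la X^i_s,\ f\Big(\sum_jc_{ij}\,C^{ij}_\delta*X^j_s-a_i(\delta)\Big)\Big\ra\,ds .
\end{equation}

\begin{theo}\label{main}
Assume $(\mathbf H)$ and let $\kappa=1/400$. For each $\mu\in\cM_*$ there is a law $\PP_\mu$ on $C([0,\infty),\cM^M)$, which does not depend on the kernels $C^{ij}$, with the following properties.
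\begin{itemize}
\item[a)] For every $T>0$, one has $d_T(\PP^\eps_\mu,\PP_\mu)\le C\eps^\kappa$.
\item[b)] For $0<t_1<\dots<t_m$, the laws of $(X_{t_1},\dots,X_{t_m})$ under $\PP^\eps_\mu$ and $\PP_\mu$ are at total variation distance at most $C\eps^\kappa$. Under $\PP_\mu$, the law of $X_t$ is carried by $\cM_*$ and is absolutely continuous with respect to its law under $\QQ_\mu$. The family $(\PP_\mu)_{\mu\in\cM_*}$ is Markov.
\item[c)] Let $f\in C^2_b(\RR^2)$. As $\delta\to0$, $L^{i,\delta}(f)$ converges in $\PP_\mu$-probability, locally uniformly in time, to a process $L^i(f)$ which does not depend on the kernels. The processes
$$\la X^i_t,f\ra-\la\mu^i,f\ra-\int_0^t\la X^i_s,D_i\Delta f+r_if\ra\,ds+L^i_t(f)$$
are continuous local martingales under $\PP_\mu$, with brackets \eqref{bracket}.
\item[d)] If $\mu\ne0$ has bounded densities, then $\PP_\mu$ does not solve \eqref{MP}--\eqref{bracket} for any bounded drift $b^i(\nu,x)=\rho_i(x)$ independent of $\nu$.
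\end{itemize}
\end{theo}

\begin{rem}
By b), the limit is at each time as singular as super-Brownian motion. By c) and d), the competition has nevertheless not been reduced to a change of the growth rates. The value of $\kappa$ is simply what our proof gives without optimization.
\end{rem}

The proof has four steps:
\begin{itemize}
\item[i)] a priori bounds with logarithmic losses, in the rest of this section;
\item[ii)] Lipschitz estimates for the free semigroup, in Section \ref{sec:reg};
\item[iii)] comparison of two nearby ranges, which gives a) and b), in Section \ref{sec:conv};
\item[iv)] identification of the limit, which gives c) and d), in Section \ref{sec:id}.
\end{itemize}

\subsection{Control of masses, tails and local densities}

Let $\mathsf e(x)=\exp\sqrt{1+|x|^2}$ and $\varpi(x)=(1+|x|^2)^2$. We measure the size of $\nu\in\cM^M$ by
$$|\nu|_\eps=1+\sum_i\Big(\la\nu^i,1\ra+\log\big(1+\la\nu^i,\mathsf e\ra\big)+\|P_{\eps^2}\nu^i\|_\infty\Big).$$
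This quantity is nonincreasing in $\eps$, and $|\mu|_\eps\lesssim1$ for $\mu\in\cM_*$. We have
\begin{equation}\label{size}
\la\nu^i,\varpi\ra\le C|\nu|_\eps^5,\qquad \|b^i_\delta(\nu,\cdot)\|_\infty\lesssim|\nu|_\eps\quad\text{for }\eps/2\le\delta\le1 .
\end{equation}
The first bound follows by splitting the integral at $|x|=2|\nu|_\eps$. The second follows from $C^{ij}_\delta\le Cp_{(\delta\vee\eps)^2}$.

\begin{lem}\label{sup}
Let $X$ solve the martingale problem from $\mu$, with a drift bounded above by a constant $a\ge1$. Let $t\le1/a$ and $\Lambda=\ell+\la\mu^i,1\ra+\|P_{\eps^2+D_it}\mu^i\|_\infty$. Then, for all $y\ge0$,
$$\PP\big(\|P_{\eps^2}X^i_t\|_\infty>C\Lambda(\ell+y)\big)\le Ce^{-y},$$
where $C$ only depends on $D_i$ and $\gamma_i$.
\end{lem}

\begin{proof}
Fix $x$ and let $f=p_{2\eps^2}(x-\cdot)$. Since the dimension is two,
$$\Theta(s):=\int_0^s\|P^i_uf\|_\infty\,du\le C\ell\qquad\text{for }s\le1 .$$
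Let $\theta=\theta_0/\Lambda$ and $v_s=\theta e^{as+\Theta(s)/\ell}P^i_sf$. For $s\le t$ we have $v_s\le C\theta P^i_sf$. If the constant $\theta_0$ is small enough, it follows that
$$\partial_sv_s-D_i\Delta v_s=\big(a+\ell^{-1}\|P^i_sf\|_\infty\big)v_s\ge av_s+\frac{\gamma_i}2v_s^2 .$$
By It\^o's formula, $\exp\la X^i_s,v_{t-s}\ra$ is a supermartingale on $[0,t]$. Hence
$$\EE\exp\big(\theta P_{2\eps^2}X^i_t(x)\big)\le\exp\big(C\theta P_{2\eps^2+D_it}\mu^i(x)\big).$$
The exponent on the right is bounded by a constant. Subtracting $1$ and integrating in $x$, we get
$$\EE\int\big(e^{\theta P_{2\eps^2}X^i_t(x)}-1\big)dx\le C\theta\la\mu^i,1\ra\le C .$$
If $|x-x'|\le\eps$, then $p_{\eps^2}(x'-\cdot)\le3p_{2\eps^2}(x-\cdot)$. The last integral is therefore at least $\pi\eps^2(e^{\theta S/3}-1)$, where $S=\|P_{\eps^2}X^i_t\|_\infty$. Thus $\EE e^{\theta S/3}\le Ce^{2\ell}$, and Markov's inequality gives the result.
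\end{proof}

\begin{lem}\label{apriori}
Let $\mu\in\cM_*$ and $T>0$. There are $C,k$ such that, for all $t\le T$,
$$\PP^\eps_\mu\Big(\sup_{s\le T}\la X_s,1\ra>C\ell^3\Big)+\PP^\eps_\mu\big(|X_t|_\eps>C\ell^k\big)\le C\eps^2 .$$
\end{lem}

\begin{proof}
The drift is bounded above by $a=C\ell$. Fix $i$. Since $\Delta\mathsf e\le C\mathsf e$, the process $e^{-(a+C)t}\la X^i_t,\mathsf e_n\ra$ is a supermartingale for each of the bounded functions $\mathsf e_n=n\mathsf e/(n+\mathsf e)$. We apply the maximal inequality and let $n\to\infty$. For $\varrho=C_1\ell$ with $C_1$ large, this gives
\begin{equation}\label{tails}
\PP^\eps_\mu\Big(\sup_{t\le T}\la X^i_t,\mathsf e\ra>e^\varrho\Big)\le Ce^{(a+C)T-\varrho}\le C\eps^2 .
\end{equation}

Let $m_t=\la X^i_t,1\ra$, and let $\vartheta$ be the first time that $\la X^i_t,\mathsf e\ra$ exceeds $e^\varrho$. Before $\vartheta$, the mass of $X^i_t$ outside the ball $B(0,\varrho)$ is at most $1$. Since $C^{ii}(0)>0$, this ball can be covered by $C\varrho^2\eps^{-2}$ disjoint squares $J$ such that $C^{ii}_\eps(x-y)\ge c\eps^{-2}$ for $x,y\in J$. By the Cauchy--Schwarz inequality,
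$$\la X^i_t,C^{ii}_\eps*X^i_t\ra\ge c\eps^{-2}\sum_JX^i_t(J)^2\ge c'\varrho^{-2}(m_t-1)_+^2 .$$
With $\theta=2/\gamma_i$, the drift of $e^{\theta m_t}$ before $\vartheta$ is thus at most
$$\theta e^{\theta m_t}\big((a+1)m_t-c_{ii}c'\varrho^{-2}(m_t-1)_+^2\big).$$
This is nonpositive when $m_t\ge m_*:=C_2\ell^3$ with $C_2$ large, and it is at most $C\ell^4e^{\theta m_*}$ otherwise. By optional stopping, $m$ reaches $2m_*$ before $T\wedge\vartheta$ with probability at most $C\ell^4e^{-\theta m_*}\le C\eps^2$.

It remains to bound $\|P_{\eps^2}X^i_t\|_\infty$. We use Lemma \ref{sup} with $y=2\ell$. If $t\le1/a$, it applies directly with $\Lambda\lesssim1$. If $t>1/a$, we apply it from time $t-1/a$ by the Markov property. Then $\Lambda\le\ell+Ca\,m_{t-1/a}$, which is $\lesssim1$ on the event $\{m_{t-1/a}\le2m_*\}$.
\end{proof}

\begin{lem}\label{free}
Suppose that $|\mu|_\eps\lesssim1$, and let $p\ge2$. Under $\QQ_\mu$, for $0\le s\le s+h\le1$,
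\begin{itemize}
\item[a)] $\big\||X_s|_\eps\big\|_p+\big\|\sup_{t\le1}\la X_t,1\ra\big\|_p\lesssim1$;
\item[b)] $\big\|\sup_{t\in[s,s+h]}\|X_t-X_s\|_{\LB^*}\big\|_p\lesssim h^{1/4}$.
\end{itemize}
\end{lem}

\begin{proof}
a) The total masses are critical Feller diffusions, so their moments are controlled by the Burkholder--Davis--Gundy (BDG) inequality. The logarithmic term of $|X_s|_\eps$ is controlled by $\QQ_\mu\la X^i_s,\mathsf e\ra\le C\la\mu^i,\mathsf e\ra$ and Markov's inequality. The last term is controlled by Lemma \ref{sup} with $a=1$.

b) Let $q=\sqrt h$. Since $\|P_q\varphi-\varphi\|_\infty\le C\sqrt q\,\|\varphi\|_{\LB}$,
$$\|X^i_t-X^i_s\|_{\LB^*}\le\|P_qX^i_t-P_qX^i_s\|_{L^1(dx)}+C\sqrt q\,\sup_{u\le1}\la X_u,1\ra .$$
By \eqref{MP},
$$P_qX^i_t-P_qX^i_s=\int_s^tD_i\Delta P_qX^i_u\,du+\mathsf m_t,\qquad \mathsf m_t(x)=\int_s^t\!\!\int p_q(x-y)\,\sM^i(du,dy).$$
The $L^1(dx)$ norm of the first term is at most $Chq^{-1}\sup_{u\le1}\la X_u,1\ra$. Since $1/\varpi$ is integrable, the $L^1(dx)$ norm of $\mathsf m_t$ is bounded by a constant times its norm in the Hilbert space $L^2(\varpi\,dx)$. In that space $\mathsf m$ is a continuous martingale, with quadratic variation at most $Cq^{-1}\int_s^{s+h}\la X^i_u,\varpi\ra du$. The BDG inequality, \eqref{size} and a) bound the three contributions by $\sqrt q+h/q+\sqrt{h/q}\le3h^{1/4}$, up to logarithmic factors.
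\end{proof}

\subsection{Girsanov densities on short time intervals}\label{sec:girs}

Let $(\tilde C^{ij})$ be a second family of kernels satisfying $(\mathbf H)$, possibly equal to the first, and let $\eps'\in[\eps/2,\eps]$. Objects built from $(\tilde C^{ij})$ carry a tilde. We denote by $N,\cE$ the processes \eqref{girs} for the drift $b_\eps$, and by $\tilde N,\tilde\cE$ those for $\tilde b_{\eps'}$. Given $u\le1$, set
$$\zeta=u\wedge\inf\{t:\la N\ra_t+\la\tilde N\ra_t\ge1\}.$$

\begin{lem}\label{short}
Suppose that $|\mu|_\eps\lesssim1$. Then
\begin{itemize}
\item[a)] $\|\cE_u-\cE_\zeta\|_1\lesssim u^2$, and $\PP^\eps_\mu(A)\lesssim\QQ_\mu(A)^{1/2}+u^2$ for all $A\in\cF_u$;
\item[b)] $\|\cE_\zeta-1\|_4\lesssim u^{1/2}$ and $\|\cE_\zeta-1-N_u\|_2\lesssim u$.
\end{itemize}
The same bounds hold for $\tilde\cE$, $\tilde N$ and $\tilde\PP^{\eps'}_\mu$.
\end{lem}

\begin{proof}
Let $\Gamma=\la N\ra_u+\la\tilde N\ra_u$. By \eqref{size} and Lemma \ref{free}, $\|\Gamma\|_p\lesssim u$ for every $p$. In particular $\QQ_\mu(\zeta<u)\le\QQ_\mu(\Gamma\ge1)\lesssim u^4$. Since $\la N\ra_\zeta\le1$, each moment of $\sup_{t\le\zeta}\cE_t$ is bounded by a constant. Hence
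$$\PP^\eps_\mu(\zeta<u)=\QQ_\mu[\cE_\zeta\mathbf 1_{\zeta<u}]\lesssim u^2 .$$
Part a) now follows from the inequalities
$$\|\cE_u-\cE_\zeta\|_1\le2\PP^\eps_\mu(\zeta<u),\qquad \PP^\eps_\mu(A)\le\QQ_\mu[\cE_\zeta\mathbf 1_A]+\PP^\eps_\mu(\zeta<u).$$

Since $\cE_t-1=\int_0^t\cE\,dN$, the BDG inequality gives $\|\sup_{t\le\zeta}|\cE_t-1|\|_4\lesssim u^{1/2}$. Finally,
$$\cE_\zeta-1-N_u=\int_0^\zeta(\cE-1)\,dN-(N_u-N_\zeta).$$
The second moments of the two terms on the right are at most $\QQ_\mu[\Gamma\sup_{t\le\zeta}|\cE_t-1|^2]$ and $\QQ_\mu[\Gamma\mathbf 1_{\Gamma\ge1}]\le\QQ_\mu[\Gamma^2]$. Both are $\lesssim u^2$.
\end{proof}

\section{Regularity of the free semigroup}\label{sec:reg}

Let $F$ be a bounded Borel function on $\cM^M$. We denote by $\omega^{(i)}$ the vector of measures whose $i$th coordinate is $\omega$ and whose other coordinates vanish. Set
$$U^i_tF(\nu,x)=\int R^i_t(x,d\omega)\ \QQ_\nu\big[F(X_t+\omega^{(i)})-F(X_t)\big].$$
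This is the derivative of $\nu\mapsto\QQ_\nu[F(X_t)]$ when mass of type $i$ is added at $x$. It will play the role that the backward semigroup plays in \cite{FoM}. The next lemma is a quantitative form of the smoothing effect of the cluster decomposition, which was used for absolute continuity in \cite{EP91}.

\begin{lem}\label{lip}
If $|F|\le1$ and $0<t\le1$, then
$$\|U^i_tF(\nu,\cdot)\|_{\LB}\le Ct^{-3/2},\qquad \|U^i_tF(\nu,\cdot)-U^i_tF(\nu',\cdot)\|_\infty\le Ct^{-5/2}\|\nu-\nu'\|_{\LB^*}.$$
\end{lem}

\begin{proof}
For $f\ge0$ in $C^2_b$, let
$$w_t(x)=\int e^{-\la\omega,f\ra}R^i_t(x,d\omega)=\frac2{\gamma_it}-V^i_tf(x).$$
By (F1), $\partial_tw=D_i\Delta w-\frac2tw+\frac{\gamma_i}2w^2$. Since $t^2w_t\to0$ uniformly as $t\to0$, we obtain $t^2w_t=\frac{\gamma_i}2\int_0^ts^2P^i_{t-s}(w_s^2)\,ds$. By uniqueness of Laplace functionals,
$$R^i_t(x,\cdot)=\frac{\gamma_i}{2t^2}\int_0^ts^2\int p_{D_i(t-s)}(x-y)\,R^i_s(y,\cdot)^{*2}\,dy\,ds,$$
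where $*2$ denotes the convolution square on $\cM$. The measure $s^2R^i_s(y,\cdot)^{*2}$ has mass $4/\gamma_i^2$, and $\|\nabla p_u\|_{L^1}\le Cu^{-1/2}$. Hence, for every bounded Borel function $g$ on $\cM$,
\begin{equation}\label{Rlip}
\Big\|\int g(\omega)R^i_t(\cdot,d\omega)\Big\|_{\LB}\le Ct^{-3/2}\|g\|_\infty .
\end{equation}
This proves the first bound.

By \eqref{Rlip} and duality, the Poisson intensities associated in (F2) with $\nu$ and $\nu'$ differ by at most $Ct^{-3/2}\|\nu-\nu'\|_{\LB^*}$ in variation norm. Coupling the two Poisson processes through their common part gives the same bound for the total variation distance between the laws of $X_t$ under $\QQ_\nu$ and $\QQ_{\nu'}$. Since $R^i_t(x,\cdot)$ has mass $2/(\gamma_it)$, the second bound follows.
\end{proof}

\begin{lem}\label{ibp}
Let $t<u$, and let $Z^i_s(x)$ be predictable with $\QQ_\mu\int_0^t\la X^i_s,(Z^i_s)^2\ra ds<\infty$. For every bounded Borel $F$,
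$$\QQ_\mu\Big[F(X_u)\sum_i\frac1{\gamma_i}\int_0^t\!\!\int Z^i_s(x)\sM^i(ds,dx)\Big]=\sum_i\int_0^t\QQ_\mu\la X^i_s,Z^i_s\,U^i_{u-s}F(X_s,\cdot)\ra\,ds .$$
\end{lem}

\begin{proof}
Suppose first that $F(\nu)=\exp(-\sum_i\la\nu^i,f_i\ra)$, with $f_i\ge0$ in $C^2_b$. By (F2), $U^i_sF(\nu,x)=-V^i_sf_i(x)\,\QQ_\nu[F(X_s)]$. By (F1) and It\^o's formula,
$$\QQ_\mu[F(X_u)\mid\cF_t]=\QQ_\mu[F(X_u)]+\sum_i\int_0^t\!\!\int U^i_{u-s}F(X_s,x)\,\sM^i(ds,dx).$$
The identity then follows from \eqref{bracket}. Both of its sides are linear in $F$ and continuous under bounded pointwise convergence. These exponentials form a multiplicative class which generates the Borel $\sigma$-field, so the monotone class theorem concludes the proof.
\end{proof}

\section{Convergence to local competition}\label{sec:conv}

We keep the notation of Section \ref{sec:girs}. The difference of the two drifts is
$$Z^i(\nu,x)=b^i_\eps(\nu,x)-\tilde b^i_{\eps'}(\nu,x)=\alpha_i-\sum_jW^{ij}*\nu^j(x),$$
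where
$$W^{ij}=c_{ij}(C^{ij}_\eps-\tilde C^{ij}_{\eps'}),\qquad\alpha_i=\frac{\gamma_i}{4\pi D_i}\int W^{ii}(x)\log\frac1{|x|}\,dx .$$
Each $W^{ij}$ has integral zero, is supported in $B(0,C\eps)$ and is bounded by $C\eps^{-2}$. By \eqref{size}, $\|Z^i(\nu,\cdot)\|_\infty\lesssim|\nu|_\eps$. We will use three time scales,
$$h=\eps^{1/2}\ \ll\ \sigma=\tau^2\ \ll\ \tau=\eps^{1/64}.$$

\subsection{Averaging of the difference of the drifts}

The choice \eqref{counter} is dictated by the following lemma.

\begin{lem}\label{aver}
For all $\nu\in\cM^M$ and all bounded Lipschitz $f$,
$$\big|\QQ_\nu\la X^i_h,f\,Z^i(X_h,\cdot)\ra\big|\lesssim\eps^{1/4}\,\|f\|_{\LB}\,(1+\la\nu,1\ra)^2 .$$
\end{lem}

\begin{proof}
Assume that $\|f\|_{\LB}\le1$, and write $A\approx B$ when $|A-B|\lesssim\eps^{1/4}(1+\la\nu,1\ra)^2$. Since $\sqrt h=\eps^{1/4}$, we have $\la P^i_s\nu^i,f\ra\approx\la\nu^i,f\ra$ for $s\le h$. In particular $\alpha_i\QQ_\nu\la X^i_h,f\ra\approx\alpha_i\la\nu^i,f\ra$.

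We next apply (F3) to $g(x,y)=f(x)W^{ij}(x-y)$. As $W^{ij}$ has integral zero,
$$\|W^{ij}*p_{D_jh}\|_\infty\le C\eps\|\nabla p_{D_jh}\|_\infty\le C\eps h^{-3/2}=C\eps^{1/4}.$$
The first term in (F3) is therefore $\approx0$. It remains to prove that
\begin{equation}\label{self}
\gamma_i\int_0^h\!\!\int\EE\big[f(z+B_u)W^{ii}(B_u-B'_u)\big]P^i_{h-u}\nu^i(dz)\,du\approx\alpha_i\la\nu^i,f\ra .
\end{equation}
The variable $\xi_u=B_u-B'_u$ has density $p_{2D_iu}$ and is independent of $B_u+B'_u$. Since $2|B_u|\le|\xi_u|+|B_u+B'_u|$, we get for $u\le h$
$$\EE\big|(f(z+B_u)-f(z))W^{ii}(\xi_u)\big|\le C(\eps+\sqrt h)\,\EE|W^{ii}(\xi_u)| .$$
Moreover $\EE|W^{ii}(\xi_u)|\le C\min(\eps^{-2},u^{-1})$, whose integral over $[0,h]$ is at most $C\ell$. The left side of \eqref{self} is thus
$$\approx\la\nu^i,f\ra\,\gamma_i\int W^{ii}(x)\int_0^hp_{2D_iu}(x)\,du\,dx .$$
The exponential integral satisfies $\int_z^\infty e^{-v}v^{-1}dv=-\log z+\text{const}+O(\sqrt z)$ for all $z>0$. Hence there is a constant $k_i$ such that, for all $x\ne0$ and $t>0$,
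\begin{equation}\label{green}
\int_0^tp_{2D_iu}(x)\,du=\frac1{4\pi D_i}\Big(\log\frac1{|x|}+\frac12\log t+k_i\Big)+O\Big(\frac{|x|}{\sqrt t}\Big).
\end{equation}
Using again that $\int W^{ii}=0$, we obtain \eqref{self}.
\end{proof}

We can now show that the state at time $u\approx\tau$ carries little information on $N_u-\tilde N_u$. Without conditioning, the bound would only be $\tau^{1/2}$.

\begin{lem}\label{forget}
If $|\mu|_\eps\lesssim1$ and $u\in[\tau,2\tau]$, then
$$\big\|\QQ_\mu[N_u-\tilde N_u\mid X_u]\big\|_2\lesssim\tau .$$
\end{lem}

\begin{proof}
Let $I=N-\tilde N$ and $Z^i_s=Z^i(X_s,\cdot)$. By Lemma \ref{free} a), $\|I_u-I_{u-\sigma}\|_2\lesssim\sqrt\sigma=\tau$. It is therefore enough to estimate $G=\QQ_\mu[I_{u-\sigma}\mid X_u]$.

Let $|F|\le1$. By Lemma \ref{ibp},
$$\QQ_\mu[F(X_u)G]=\sum_i\int_0^{u-\sigma}\QQ_\mu\la X^i_s,Z^i_s\,U^i_{u-s}F(X_s,\cdot)\ra\,ds .$$
Throughout this integral, $u-s\ge\sigma$. By Lemmas \ref{lip} and \ref{free}, the times $s\le h$ contribute $\lesssim h\sigma^{-3/2}$.

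For $s>h$ we replace $U^i_{u-s}F(X_s,\cdot)$ by $f_s=U^i_{u-s}F(X_{s-h},\cdot)$. By the same two lemmas, the error is
$$\lesssim\sigma^{-5/2}\,\QQ_\mu\big[|X_s|_\eps^2\,\|X_s-X_{s-h}\|_{\LB^*}\big]\lesssim\sigma^{-5/2}h^{1/4}.$$
The function $f_s$ is $\cF_{s-h}$-measurable and $\|f_s\|_{\LB}\le C\sigma^{-3/2}$. The Markov property at time $s-h$ and Lemma \ref{aver} give
$$|\QQ_\mu\la X^i_s,Z^i_sf_s\ra|\lesssim\sigma^{-3/2}\eps^{1/4}.$$
Taking the supremum over $F$, we obtain $\|G\|_1\lesssim\sigma^{-5/2}\eps^{1/8}=\tau^3$. Since $\|G\|_4\le\|I_{u-\sigma}\|_4\lesssim1$, H\"older's inequality yields
$$\|G\|_2^2\le\|G\|_1^{2/3}\|G\|_4^{4/3}\lesssim\tau^2 .\qedhere$$
\end{proof}

\subsection{Comparison on a time grid}

We use the Hellinger distance, defined by $H^2(\pi,\tilde\pi)=\int(\sqrt{d\pi}-\sqrt{d\tilde\pi})^2$. It satisfies $H^2/2\le d_{TV}\le H$.

\begin{prop}\label{step}
Let $|\mu|_\eps\lesssim1$ and $u\in[\tau,2\tau]$. If $\pi$ and $\tilde\pi$ are the laws of $X_u$ under $\PP^\eps_\mu$ and $\tilde\PP^{\eps'}_\mu$, then $H^2(\pi,\tilde\pi)\lesssim\tau^2$.
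\end{prop}

\begin{proof}
Let $q=\QQ_\mu[\cE_\zeta\mid X_u]$ and $\tilde q=\QQ_\mu[\tilde\cE_\zeta\mid X_u]$. By Lemma \ref{short} a), these are at $L^1$ distance $\lesssim\tau^2$ from the densities of $\pi$ and $\tilde\pi$ with respect to the free law of $X_u$. It is thus enough to bound $\QQ_\mu[(\sqrt q-\sqrt{\tilde q})^2]$.

For $x,y\ge0$,
$$(\sqrt x-\sqrt y)^2\le2(x-y)^2+4(x-1)^4 .$$
This is clear if $x\ge1/2$. Otherwise the left side is at most $|x-y|\le(x-y)^2+1/4$. By Lemma \ref{short} b), $\|q-1\|_4^4\lesssim\tau^2$. By the same lemma and Lemma \ref{forget},
$$\|q-\tilde q\|_2\lesssim\tau+\big\|\QQ_\mu[N_u-\tilde N_u\mid X_u]\big\|_2\lesssim\tau .\qedhere$$
\end{proof}

The following form of the subadditivity of $H^2$ is standard. We include its short proof.

\begin{lem}\label{chain}
Consider two Markov chains with $n$ steps, the same initial state, and transition kernels $\pi_k$ and $\tilde\pi_k$. Suppose that $H^2(\pi_k(\nu,\cdot),\tilde\pi_k(\nu,\cdot))\le\eta$ for all $k$ and all $\nu$ in a Borel set $\mathcal G$. Suppose also that the first chain visits $\mathcal G^c$ with probability at most $\eta'$. Then the laws of the two chains are at total variation distance at most $2\sqrt{n\eta}+\eta'$.
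\end{lem}

\begin{proof}
We may assume that $\eta\le1$. Introduce a third chain, with kernel $\tilde\pi_k$ on $\mathcal G$ and $\pi_k$ on $\mathcal G^c$. Integrating from the last step to the first shows that its Hellinger affinity $1-H^2/2$ with the first chain is at least $(1-\eta/2)^n$. These two laws are therefore at total variation distance at most $\sqrt{n\eta}$. In particular the third chain visits $\mathcal G^c$ with probability at most $\eta'+\sqrt{n\eta}$. It can be coupled with the second chain so that they agree until this happens.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} a) and b)]
Choose a grid $0=s_0<\dots<s_n=T$ with steps in $[\tau,2\tau]$, so that $n\le T/\tau$. For small $\eps$, it can be chosen to contain any given times $t_1,\dots,t_m\le T$.

Let $\mathcal G=\{\nu:|\nu|_\eps\le C\ell^k\}$. Since $|\cdot|_\eps\le|\cdot|_{\eps'}$, Lemma \ref{apriori} allows us to choose $C,k$ such that, under both $\PP^\eps_\mu$ and $\tilde\PP^{\eps'}_\mu$, all the $X_{s_j}$ belong to $\mathcal G$ with probability at least $1-Cn\eps^2$. By Proposition \ref{step} and Lemma \ref{chain}, the two laws of $(X_{s_0},\dots,X_{s_n})$ satisfy
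\begin{equation}\label{grid}
d_{TV}\lesssim\sqrt{n\tau^2}+n\eps^2\lesssim\tau^{1/2}.
\end{equation}

We next control the paths between grid points. Let $\nu\in\mathcal G$ and
$$A=\Big\{\sup_{t\le2\tau}\|X_t-X_0\|_{\LB^*}>\tau^{1/5}\Big\}.$$
Lemma \ref{free} b) with $p=80$ gives $\QQ_\nu(A)\lesssim\tau^4$. By Lemma \ref{short} a), $\PP^\eps_\nu(A)+\tilde\PP^{\eps'}_\nu(A)\lesssim\tau^2$. Now couple the two processes so that their values on the grid differ with the probability \eqref{grid}. Summing over the $n$ intervals, we see that their uniform distance exceeds $2\tau^{1/5}$ with probability $\lesssim\tau^{1/2}$. Since $\tau^{1/5}=\eps^{1/320}$,
\begin{equation}\label{cauchy}
d_T(\PP^\eps_\mu,\tilde\PP^{\eps'}_\mu)\le C\eps^\kappa\qquad\text{for all }\eps'\in[\eps/2,\eps].
\end{equation}

Take $\tilde C^{ij}=C^{ij}$ and sum \eqref{cauchy} over dyadic scales. The family $(\PP^\eps_\mu)$ is Cauchy for $d_T$, and it converges at rate $\eps^\kappa$. The limits are consistent in $T$ and define $\PP_\mu$. Applying \eqref{cauchy} to two different families shows that $\PP_\mu$ does not depend on the kernels. This proves a). Summing \eqref{grid} in the same way gives the total variation bound in b).

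Absolute continuity with respect to the free law of $X_t$ holds under $\PP^\eps_\mu$ by \eqref{girs}, and it is preserved by limits in total variation. We claim that $X_t\in\cM_*$ almost surely under $\QQ_\mu$, hence under $\PP_\mu$. For $t\le1$ this follows from (F4), Lemma \ref{sup} with $y=2\ell$, and the Borel--Cantelli lemma along $\eps=2^{-j}$. For larger $t$ it follows by the Markov property.

Finally, let $\Phi$ and $F$ be bounded Borel functions and $s>0$. In the identity
$$\EE^\eps_\mu\big[\Phi(X_{t_1},\dots,X_{t_m})F(X_{t_m+s})\big]=\EE^\eps_\mu\big[\Phi(X_{t_1},\dots,X_{t_m})\,\EE^\eps_{X_{t_m}}F(X_s)\big],$$
the inner expectation converges boundedly and pointwise on $\cM_*$, and the outer laws converge in total variation. Passing to the limit gives the Markov property.
\end{proof}

\section{Identification of the limiting process}\label{sec:id}

Fix $i$, $f\in C^2_b(\RR^2)$ and $\mu\in\cM_*$. For $\delta'\in[\delta/2,\delta]$, let
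$$Y_t=\tilde L^{i,\delta'}_t(f)-L^{i,\delta}_t(f)=\int_0^ty_s\,ds,\qquad y_s=\la X^i_s,f\,Z^i(X_s,\cdot)\ra,$$
where $Z$ is now built from the ranges $\delta$ and $\delta'$. We write $\PP^0_\mu=\PP_\mu$.

\begin{lem}\label{Lcauchy}
For all $0\le\eps\le\delta$,
$$\PP^\eps_\mu\Big(\sup_{t\le T}|Y_t|>\delta^\kappa\Big)\le C\delta^\kappa,$$
where $C$ does not depend on $\eps$, $\delta$ or $\delta'$.
\end{lem}

\begin{proof}
Let $\beta=5/\kappa$. Suppose first that $\delta^\beta\le\eps\le\delta$, so that $\ell$ and $\log(1/\delta)$ are comparable. Let $|\nu|_\eps\lesssim1$, and work under $\QQ_\nu$. By \eqref{size} and Lemma \ref{free}, $\|y_s\|_p\lesssim1$ for $s\le1$. By Lemma \ref{aver} with $\delta$ in place of $\eps$,
$$\big\|\QQ_\nu[y_s\mid\cF_{s-\sqrt\delta}]\big\|_2\lesssim\delta^{1/4}\qquad\text{for }\sqrt\delta\le s\le1 .$$
We write $Y_t^2$ as a double integral and separate the pairs of times at distance less than $\sqrt\delta$ from the others. This gives
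\begin{equation}\label{L2}
\QQ_\nu[Y_t^2]\lesssim\delta^{1/4}\qquad\text{for }t\le1 .
\end{equation}
Let $u=\delta^{1/32}$. By Markov's inequality, the event
$$\{|Y_u|>u^2\}\cup\Big\{\int_0^u|y_s|\,ds>u^{1/2}\Big\}$$
has $\QQ_\nu$-probability $\lesssim u^4$. By Lemma \ref{short} a), it has $\PP^\eps_\nu$-probability $\lesssim u^2$. We apply this on each interval $[ju,(j+1)u]$ which meets $[0,T]$, using the Markov property and Lemma \ref{apriori}. We obtain
\begin{equation}\label{supY}
\PP^\eps_\mu\Big(\sup_{t\le T}|Y_t|>Cu^{1/2}\Big)\lesssim u,
\end{equation}
which is stronger than the claim.

Suppose now that $0\le\eps<\delta^\beta$. By Theorem \ref{main} a) and Strassen's theorem, $\PP^\eps_\mu$ and $\PP^{\delta^\beta}_\mu$ can be coupled so that the two paths are at uniform distance at most $C\delta^5$, except with probability $C\delta^5$. On paths of total mass at most $m$, the functional $\sup_{t\le T}|Y_t|$ is Lipschitz with constant $C\delta^{-3}(1+m)$, because $\|C^{ij}_\delta\|_{\LB}\le C\delta^{-3}$. By Lemma \ref{apriori} for the range $\delta^\beta$, we may take $m=C\log^3(1/\delta)$. The claim follows from \eqref{supY} for that range.
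\end{proof}

\begin{proof}[Proof of Theorem \ref{main} c)]
We sum Lemma \ref{Lcauchy} over dyadic scales. With $\eps=0$, this shows that $L^{i,\delta}(f)$ converges in $\PP_\mu$-probability to a continuous adapted process $L^i(f)$, which does not depend on the kernels. With $0<\eps\le\delta$, it gives
$$\PP^\eps_\mu\Big(\sup_{t\le T}|L^{i,\eps}_t(f)-L^{i,\delta}_t(f)|>C\delta^\kappa\Big)\le C\delta^\kappa .$$
For fixed $\delta$, $L^{i,\delta}(f)$ is a continuous functional of the path. We let $\eps\to0$ and then $\delta\to0$. It follows that the law of $(X,L^{i,\eps}(f))$ under $\PP^\eps_\mu$ converges to that of $(X,L^i(f))$ under $\PP_\mu$, jointly for finitely many pairs $(i,f)$.

Under $\PP^\eps_\mu$, the local martingale \eqref{MP} is the process in the statement with $L^{i,\eps}$ in place of $L^i$. If continuous local martingales converge in law, jointly with other adapted processes, their limits are local martingales in the filtration generated by all the limiting processes \cite[Section IX.1]{JS}. We conclude by applying this to $\sM^i_t(f)$ and to $\sM^i_t(f)\sM^j_t(g)-\mathbf 1_{i=j}\gamma_i\int_0^t\la X^i_s,fg\ra ds$.
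\end{proof}

\begin{proof}[Proof of Theorem \ref{main} d)]
Choose $i$ with $\mu^i\ne0$ and write $L^\delta=L^{i,\delta}(1)$. We first study this functional under $\QQ_\mu$, for $t\le1$. By \eqref{L2} with $\eps=\delta$, $L^\delta_t$ converges in $L^2$ to some $L_t$, and $\|L_t-L^\delta_t\|_2\le C\delta^{1/8}\log^k(1/\delta)$. By \eqref{size} and Lemma \ref{free}, we also have $\|L^\delta_{t+u}-L^\delta_t\|_2\le Cu\log^k(1/\delta)$. Taking $\delta=u^8$ gives
$$\|L_{t+u}-L_t\|_2\le Cu\log^k(1/u).$$
Thus $L$ has zero quadratic variation.

Next, by (F3) and the boundedness of the densities of $\mu$,
$$\QQ_\mu[L^\delta_t]=O(t)+\gamma_ic_{ii}\la\mu^i,1\ra\int_0^t\!\!\int C^{ii}_\delta(x)\Big(\int_0^sp_{2D_iu}(x)\,du-\frac1{4\pi D_i}\log\frac1{|x|}\Big)dx\,ds,$$
uniformly in $\delta$. We let $\delta\to0$ and use \eqref{green} to obtain
\begin{equation}\label{tlogt}
\QQ_\mu[L_t]=\frac{\gamma_ic_{ii}}{8\pi D_i}\la\mu^i,1\ra\,t\log t+O(t).
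\end{equation}

Suppose now that $\PP_\mu$ solves the martingale problem with a bounded drift $(\rho_j(x))$. By \eqref{girs}, $\PP_\mu$ and $\QQ_\mu$ are equivalent on $\cF_1$, so that $L_t=L^i_t(1)$ almost surely. Comparing \eqref{MP} with c), we see that $L^i_t(1)-\int_0^t\la X^i_s,r_i-\rho_i\ra ds$ is a continuous local martingale under $\PP_\mu$. Its quadratic variation is zero, so it vanishes, under both laws. Hence $\QQ_\mu[L_t]=O(t)$. This contradicts \eqref{tlogt} as $t\to0$.
\end{proof}

\section{Concluding remarks}

We have shown that planar populations with demographic noise admit a model with strictly local competition, within and between species. When the range of competition is small, the range and the shape of the kernels affect the dynamics only through the constants \eqref{counter}. A population with growth rate $r_i$ and range $\eps$ thus corresponds to a local model with the smaller growth rate $r_i-a_i(\eps)$. This correction is absent from the deterministic theory of \cite{FoM}.

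Several questions are not settled here. We prove that the limit exists, does not depend on the approximating kernels and solves the renormalized martingale problem, but we do not prove that this martingale problem has no other solution. Our estimates hold on bounded time intervals and do not decide between survival and extinction, for which one expects a phase transition as in \cite{MT94}. Finally, in dimension three the competition between relatives diverges like $1/\eps$, and the logarithmic bounds on which our proof rests are no longer available.

\begin{thebibliography}{99}\small
\bibitem{AL} R.~J. Adler and M. Lewin. Local time and Tanaka formulae for super Brownian and super stable processes. \emph{Stochastic Process. Appl.} 41 (1992).
\bibitem{BP} B. Bolker and S.~W. Pacala. Using moment equations to understand stochastically driven spatial pattern formation in ecological systems. \emph{Theor. Popul. Biol.} 52 (1997).
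\bibitem{CS} J.~L. Cardy and R.~L. Sugar. Directed percolation and Reggeon field theory. \emph{J. Phys. A} 13 (1980).
\bibitem{CP} J.~T. Cox and E.~A. Perkins. Renormalization of the two-dimensional Lotka--Volterra model. \emph{Ann. Appl. Probab.} 18 (2008).
\bibitem{D} D.~A. Dawson. Geostochastic calculus. \emph{Canad. J. Statist.} 6 (1978).
\bibitem{DP} R. Durrett and E.~A. Perkins. Rescaled contact processes converge to super-Brownian motion in two or more dimensions. \emph{Probab. Theory Related Fields} 114 (1999).
\bibitem{Dy} E.~B. Dynkin. Representation for functionals of superprocesses by multiple stochastic integrals, with applications to self-intersection local times. \emph{Ast\'erisque} 157--158 (1988).
\bibitem{E} A.~M. Etheridge. Survival and extinction in a locally regulated population. \emph{Ann. Appl. Probab.} 14 (2004).
\bibitem{EKLRT} A.~M. Etheridge, T.~G. Kurtz, I. Letter, P.~L. Ralph and T. Tsui Ho Lung. Looking forwards and backwards: dynamics and genealogies of locally regulated populations. arXiv:2305.14488.
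\bibitem{EP91} S.~N. Evans and E.~A. Perkins. Absolute continuity results for superprocesses with some applications. \emph{Trans. Amer. Math. Soc.} 325 (1991).
\bibitem{EP94} S.~N. Evans and E.~A. Perkins. Measure-valued branching diffusions with singular interactions. \emph{Canad. J. Math.} 46 (1994).
\bibitem{EP98} S.~N. Evans and E.~A. Perkins. Collision local times, historical stochastic calculus, and competing species. \emph{Electron. J. Probab.} 3 (1998).
\bibitem{FoM} J. Fontbona and S. M\'el\'eard. Non local Lotka--Volterra system with cross-diffusion in an heterogeneous medium. \emph{J. Math. Biol.} 70 (2015), 829--854.
\bibitem{FM} N. Fournier and S. M\'el\'eard. A microscopic probabilistic description of a locally regulated population and macroscopic approximations. \emph{Ann. Appl. Probab.} 14 (2004).
\bibitem{JS} J. Jacod and A.~N. Shiryaev. \emph{Limit Theorems for Stochastic Processes}, 2nd ed. Springer, 2003.
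\bibitem{J} H.~K. Janssen. On the nonequilibrium phase transition in reaction-diffusion systems with an absorbing stationary state. \emph{Z. Phys. B} 42 (1981).
\bibitem{LXY} P.-S. Li, J. Xiong and X. Yang. Well-posedness and particle approximation for a stochastic heat equation with density-dependent branching noise. arXiv:2612.06210.
\bibitem{MT94} C. Mueller and R. Tribe. A phase transition for a stochastic PDE related to the contact process. \emph{Probab. Theory Related Fields} 100 (1994).
\bibitem{MT95} C. Mueller and R. Tribe. Stochastic p.d.e.'s arising from the long range contact and long range voter processes. \emph{Probab. Theory Related Fields} 102 (1995).
\bibitem{My} L. Mytnik. Uniqueness for a competing species model. \emph{Canad. J. Math.} 51 (1999).
\bibitem{N} E. Nelson. A quartic interaction in two dimensions. In \emph{Mathematical Theory of Elementary Particles}. MIT Press, 1966.
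\bibitem{P} E.~A. Perkins. Dawson--Watanabe superprocesses and measure-valued diffusions. In \emph{Lectures on Probability Theory and Statistics (Saint-Flour, 1999)}, Lecture Notes in Math. 1781. Springer, 2002.
\bibitem{R} J. Rosen. Renormalization and limit theorems for self-intersections of superprocesses. \emph{Ann. Probab.} 20 (1992).
\end{thebibliography}

\end{document}
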